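# The Alekseev–Torossian connection is the Chern–Simons connection to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alekseev and Torossian built a flat connection and an associator from integrals over trees in the plane. Perturbative Chern–Simons theory gives another flat connection, due to Poirier, built from integrals over graphs of all loop orders in $\mathbb R^3$. We prove that the two connections are equal. More generally, every flat connection built from these graph integrals is an image of the Alekseev–Torossian connection. It follows that the Bott–Taubes anomaly vanishes in all degrees greater than one, and that the perturbative Chern–Simons invariant of links is the Kontsevich integral.

## 1. Introduction

Let $\mathrm{Conf}_n\subset\mathbb C^n$ be the space of $n$ distinct points, and put $\theta_{ij}=\arg(z_j-z_i)$. Let $\mathfrak t_n$ be the completed real Lie algebra with generators $t_{ij}=t_{ji}$ of degree one and relations
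$$[t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0\qquad(i,j,k,l\text{ distinct}).$$
Let $\mathcal A_n$ be the completed algebra of Jacobi diagrams on $n$ vertical strands, modulo AS, IHX and STU. Sending $t_{ij}$ to the chord between strands $i$ and $j$ defines a homomorphism $\iota:\widehat U(\mathfrak t_n)\to\mathcal A_n$. Elements of its image are called *horizontal*.

### Previous results

Alekseev and Torossian [AT] defined a connection $\omega_n$ on $\mathrm{Conf}_n$ (their $\omega_n^\infty$) as a sum over trees. They proved that it is flat. They also proved that the parallel transport $\Phi_{AT}$ of $\omega_3$ between $1(23)$ and $(12)3$ satisfies the associator axioms in the group of tangential automorphisms of a free Lie algebra.

Ševera and Willwacher [SW] showed that $\omega_n$ takes values in $\mathfrak t_n$, so $\Phi_{AT}$ is a Drinfeld associator. Rossi and Willwacher [RW] joined $\Phi_{AT}$ to the KZ associator by a one-parameter family, and deduced that its coefficients are rational polynomials in multiple zeta values and $1/\pi i$. Furusho [F] expressed the coefficients as iterated integrals.

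In three dimensions, Bott–Taubes [BT], Altschuler–Freidel [AF], Poirier [P1] and others constructed the perturbative Chern–Simons invariant of links. Poirier [P2] extended it to a functor $Z^\ell$ on framed $q$-tangles. On braids, $Z^\ell$ is the transport of a flat $\mathcal A_n$-valued connection $P_n$, defined as a sum over graphs with any number of loops.

The braiding of this theory depends on the *Bott–Taubes anomaly* $\alpha\in\mathcal A_1$. The degree-one part of $\alpha$ is $\Theta/2$, where $\Theta$ is the diagram with one chord. The anomaly vanishes in even degrees and in degree 3, and Poirier reports a computer proof in degree 5 [P1]. Lescop [L1] showed that the Chern–Simons invariant is obtained from the Kontsevich integral $Z^K$ by inserting $2\alpha$ into every chord. To my knowledge, the vanishing of $\alpha$ in odd degrees $\ge7$, and hence the equality of the two invariants, has remained open.

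### New results

Let $\Phi_{CS}\in\mathcal A_3$ be the transport of $P_3$ along the real path that defines $\Phi_{AT}$. The first theorem extends the associator theorem of [AT] and [SW] from trees to all loop orders.

**Theorem 1.** For every $n$ we have $P_n=\iota(\omega_n)$. In particular $\Phi_{CS}=\iota(\Phi_{AT})$. Thus $\Phi_{CS}$ is horizontal, and it satisfies the pentagon and hexagon equations with braiding exactly $\exp(t_{12}/2)$.

No gauge transformation or twist is involved. The equality comes from the following converse to the flatness theorem of [AT]. A *graph connection*, defined in Section 2, is a sum of Chern–Simons graph integrals with arbitrary coefficients in a graded algebra.

**Theorem 2.** Let $A$ be a flat graph connection on $\mathrm{Conf}_n$ with values in a complete graded algebra $R$. There is a unique continuous graded homomorphism $\varphi:\widehat U(\mathfrak t_n)\to R$ with $A=\varphi(\omega_n)$.

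**Theorem 3.** The Bott–Taubes anomaly is $\alpha=\Theta/2$. Consequently $Z^\ell(L)=Z^K(L)$ for every framed link $L$.

The proofs rest on one observation. In cylindrical coordinates, a Chern–Simons integrand is the product of the planar angle forms of *all* edges with a form that involves no angles. Two ideas from the proofs of Kontsevich's vanishing lemma still apply to such products. They are Kontsevich's exchange of $d\arg$ with $d\log|\cdot|$ [K, §6.6], and Khovanskii's use of the non-surjectivity of the logarithm map [Kh]. For trees, Lemma 3 below is close to Goncharov's theory of Hodge correlators [G].

## 2. Graph forms and the two connections

### Graph forms

A *diagram* $\Gamma$ is a finite connected simple graph with the following data and properties.

- Its vertices are trivalent (the set $T$) or univalent (the set $U$ of *legs*). Its edges (the set $E$) are oriented.
- Each leg $u$ is assigned to a strand $i(u)\in\{1,\dots,n\}$, and the legs on each strand are linearly ordered.
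- At least two strands carry legs.

The degree of $\Gamma$ is $k=(|T|+|U|)/2$. Counting half-edges gives
$$2|E|=3|T|+|U|,\qquad |E|=|T|+k. \tag{1}$$

A configuration of $\Gamma$ over $z\in\mathrm{Conf}_n$ assigns a point $x_v=(w_v,q_v)\in\mathbb C\times\mathbb R$ to each vertex. We require that $w_u=z_{i(u)}$ for each leg, that the heights $q_u$ on each strand respect the given order, and that adjacent vertices have different positions.

Let $C_\Gamma$ be the space of configurations modulo vertical translation. The projection $\pi:C_\Gamma\to\mathrm{Conf}_n$ has fibres of dimension $2|E|-1$. These are open subsets of one vector space, whose orientation we fix.

For an edge $e$, let $x_e=(w_e,q_e)$ be the difference of the positions of its endpoints. The Gauss map is
$$G:C_\Gamma\to(S^2)^E,\qquad G=(x_e/|x_e|)_{e\in E}.$$
Put $\Omega_\Gamma=G^*\mathrm{vol}$, where $\mathrm{vol}$ is the product of the round area forms of mass one. For a straight segment $\sigma\subset\mathrm{Conf}_n$, put
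$$C_\Gamma(\sigma)=\pi^{-1}(\sigma),\qquad \|\Gamma\|_\sigma=\int_{C_\Gamma(\sigma)}|\Omega_\Gamma|.$$

**Lemma 1.** We have $\|\Gamma\|_\sigma=\mathrm{vol}\big(G(C_\Gamma(\sigma))\big)\le1$.

*Proof.* Use as coordinates on $C_\Gamma(\sigma)$ an affine parameter of $\sigma$, the $w_v$ for $v\in T$, and the heights modulo translation. Each $x_e$ is an affine function of these coordinates. The preimage of $y\in(S^2)^E$ is defined by the conditions $x_e\in\mathbb R_{>0}\,y_e$ and by linear inequalities, so it is convex.

The source and target of $G$ both have dimension $2|E|$. By Sard's theorem, almost every preimage is discrete, and therefore has at most one point. The area formula gives the result. ∎

Apply Lemma 1 to segments parallel to the real coordinate axes. By Fubini's theorem, the fibre integral
$$\eta_\Gamma=\pi_*\Omega_\Gamma$$
converges absolutely almost everywhere and is a locally integrable 1-form. On *every* segment $\sigma$, fibre integration also gives an integrable 1-form, with $\int_\sigma\eta_\Gamma=\int_{C_\Gamma(\sigma)}\Omega_\Gamma$. Equality of combinations of the $\eta_\Gamma$ will mean equality on every segment.

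### Cylindrical coordinates

Let $D$ be the open cone of allowed heights modulo translation, and let
$$Y=\{(z,w)\in\mathrm{Conf}_n\times\mathbb C^T:\ w_e\ne0\text{ for all }e\}.$$
Write $\rho:Y\to\mathrm{Conf}_n$ for the projection. The subset $Y\times D\subset C_\Gamma$ has full measure in every fibre. On it put
$$w_e=\exp(r_e+i\theta_e),\qquad h_e=\frac{q_e}{2\sqrt{\exp(2r_e)+q_e^2}}.$$
The area form of the edge $e$ is $\frac1{2\pi}d\theta_e\wedge dh_e$. Writing $d\theta_I=\bigwedge_{e\in I}d\theta_e$, and similarly $dr_I$, we obtain
$$\Omega_\Gamma=d\theta_E\wedge\Xi,\qquad \Xi=\pm(2\pi)^{-|E|}\bigwedge_{e\in E}dh_e. \tag{2}$$
The form $\Xi$ involves only the variables $(r,q)\in\mathbb R^E\times D$. For the chord between strands $i$ and $j$, formula (2) gives $\eta_\Gamma=\pm d\theta_{ij}/2\pi$.

### Graph connections

Let $R=\mathbb R\oplus\prod_{k\ge1}R_k$ be a complete graded associative algebra. A *graph connection* is a series
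$$A=\sum_\Gamma\eta_\Gamma\,a_\Gamma,\qquad a_\Gamma\in R_{\deg\Gamma}.$$
It has finitely many terms in each degree. Its transport along a polygonal path is the solution of $dg=gA$, given by iterated integrals.

We call $A$ *flat* if the transport around every solid triangle in $\mathrm{Conf}_n$ is $1$. Transport then depends only on the homotopy class of the path. For smooth $A$, flatness is the equation $dA+\frac12[A,A]=0$. We use these conventions for both connections below, and we order the stacking product of $\mathcal A_n$ to agree with concatenation of paths.

**The Chern–Simons connection.** With the standard orientations, Poirier's connection is
$$P_n=\sum_\Gamma\frac{\eta_\Gamma\,[\Gamma]}{|\mathrm{Aut}\,\Gamma|}=\frac1{2\pi}\sum_{i<j}\iota(t_{ij})\,d\theta_{ij}+(\text{degree}\ge2).$$
Our definition of a diagram omits only graphs that contribute zero. A double edge contributes the square of an area form. For a disconnected graph, $G$ is invariant under vertical translation of one component. For a graph on a single strand, $G$ is invariant under dilation about a point of that strand.

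We use the following known result.

**(A)** [P2, Proposition 2.9], [L2, Proposition 15.18]. *The connection $P_n$ is flat, and the value of $Z^\ell$ on a braid is its transport.*

**The Alekseev–Torossian connection.** Let $\tau$ be a unitrivalent tree whose legs are assigned to strands but are not ordered. Define $Y$ and $\rho$ as above, and put
$$\vartheta_\tau=(2\pi)^{-|E|}\rho_*(d\theta_E).$$
By definition, the degree-$k$ part of $\omega_n$ is a combination of the $\vartheta_\tau$ with $\deg\tau=k$. Its coefficients are tangential derivations of degree $k$.

**(B)** [AT], [SW]. *The connection $\omega_n$ is flat and takes values in the subalgebra $\mathfrak t_n\subset\mathfrak{tder}_n$. Its degree-one part is $\frac1{2\pi}\sum_{i<j}t_{ij}\,d\theta_{ij}$. The transport $\Phi_{AT}$ is a Drinfeld associator with braiding $\exp(t_{12}/2)$.*

We check that $\omega_n$ is a graph connection. For a tree, the $q_e$ are linear coordinates on the space of all heights modulo translation. For fixed $r$, the integral of $\bigwedge_e dh_e$ over that space is therefore $\pm1$. The cones $D$ for the various orderings of the legs partition the space, up to a null set. Hence (2) gives
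$$\vartheta_\tau=\sum_{\Gamma}\pm\,\eta_\Gamma, \tag{3}$$
where $\Gamma$ runs over the orderings of the legs of $\tau$ on each strand. Applying a graded linear projection $\mathfrak{tder}_n\to\mathfrak t_n$ to the coefficients does not change $\omega_n$. So $\omega_n$ is a flat graph connection with values in $\widehat U(\mathfrak t_n)$.

## 3. Short segments contribute little

**Lemma 2.** Let $z^0\in\mathbb C^n$, with coincidences allowed. Suppose that the points $z^0_{i(u)}$, $u\in U$, are not all equal. If the segments $\sigma_m\subset\mathrm{Conf}_n$ shrink to $z^0$, then $\|\Gamma\|_{\sigma_m}\to0$.

*Proof.* We may assume that $\Omega_\Gamma$ is not identically zero. For a set $S$ of vertices, let $E_S$ be the set of edges inside $S$, and let $b_S$ be the number of edges with exactly one end in $S$.

First we show that
$$b_S\ge3\quad\text{for every nonempty connected }S\subset T. \tag{4}$$
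This count appears in [P1]. It is clear if $|S|=1$. If $|S|\ge2$, the directions of the edges in $E_S$ depend only on the configuration of $S$ modulo translation and dilation. That space has dimension $3|S|-4$. Since $\Omega_\Gamma\not\equiv0$, we get
$$3|S|-b_S=2|E_S|\le3|S|-4,$$
which proves (4).

For $y\in(S^2)^E$, let $H(y)$ be the set of $z\in\mathbb C^n$ for which the linear system
$$w_u=z_{i(u)}\quad(u\in U),\qquad x_e\in\mathbb R\,y_e\quad(e\in E)$$
has a solution $(x_v)$. No inequalities are imposed here. Thus $H(y)$ is a real linear subspace, and in particular it is closed. We claim that $z^0\notin H(y)$ for almost every $y$.

Suppose that $x$ is a solution over $z^0$. Partition the vertices into *blocks*, namely the connected components for the edges with $x_e=0$. Let $E'$ be the set of edges joining different blocks. The hypothesis on $z^0$ forces at least two blocks. Since $\Gamma$ is connected, $b_S\ge1$ for every block $S$.

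A block containing a leg lies on a fixed vertical line, so its position has one parameter. A block without legs has three parameters, and it satisfies $b_S\ge3$ by (4). Modulo vertical translation, the configurations with a given partition therefore depend on at most
$$\sum_S b_S-1=2|E'|-1$$
parameters. For $e\in E'$ we have $y_e=\pm x_e/|x_e|$. Hence $(y_e)_{e\in E'}$ lies in a null subset of $(S^2)^{E'}$ that depends only on the partition. There are finitely many partitions, so the claim follows.

If $z^0\notin H(y)$, then $\sigma_m$ misses $H(y)$ for large $m$, and so $y\notin G(C_\Gamma(\sigma_m))$. Thus the indicator functions of the sets $G(C_\Gamma(\sigma_m))$ tend to zero almost everywhere. Lemma 1 and dominated convergence finish the proof. ∎

## 4. Two consequences of the complex structure

On a complex manifold, let $J$ act on forms of type $(p,p')$ as multiplication by $i^{p-p'}$. This is an automorphism of the algebra of real forms. It fixes functions and forms of top degree. It commutes with $\rho_*$, which lowers type by $(|T|,|T|)$. Since $dr_e+i\,d\theta_e=dw_e/w_e$ has type $(1,0)$,
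$$J\,d\theta_e=dr_e,\qquad J\,dr_e=-d\theta_e. \tag{5}$$

**Lemma 3.** For every diagram $\Gamma$, we have $d(J\eta_\Gamma)=0$ on $\mathrm{Conf}_n$ in the sense of distributions.

*Proof.* Choose $\chi_m\in C_c^\infty(\mathbb R^E\times D)$ with $0\le\chi_m\le1$ and $\chi_m\to1$ pointwise. Put
$$\eta^{(m)}=\pi_*\big(\chi_m(r,q)\,\Omega_\Gamma\big).$$
By Lemma 1 and dominated convergence, $\eta^{(m)}\to\eta_\Gamma$ in $L^1_{\rm loc}$. It suffices to prove that each $J\eta^{(m)}$ is closed.

Integrate over $D$ first. By (2),
$$\eta^{(m)}=\sum_{I\subset E}\rho_*\big(F_I(r)\,d\theta_E\wedge dr_I\big),\qquad F_I\in C_c^\infty(\mathbb R^E),$$
where only subsets with $|I|=|E|-\dim D$ occur.

The map $\rho$ is proper on the support of $F_I(r)$. Indeed, $\Gamma$ is connected and has a leg, so bounds on $z$ and upper bounds on the $r_e$ bound all the $w_v$. Lower bounds on the $r_e$ keep the $w_e$ away from zero.

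By (5),
$$J\eta^{(m)}=\sum_I\pm\,\rho_*\big(F_I(r)\,dr_E\wedge d\theta_I\big).$$
The form $F_I(r)\,dr_E$ is pulled back from a form of top degree on $\mathbb R^E$, so it is closed. The form $d\theta_I$ is closed too. The fibre integral of a closed form with proper support is closed. ∎

A *meridian* for the pair $(i,j)$ is a loop in which $z_i$ runs once around a small triangle centred at $z_j$, while the other points stay fixed.

**Lemma 4.** Suppose that $\Gamma$ has degree $k\ge2$ and that all its legs lie on strands $i$ and $j$. Then $\int_\lambda\eta_\Gamma=0$ for every meridian $\lambda$ of $(i,j)$.

*Proof.* **Step 1: remove dilations and rotations.** Translate so that $z_j=0$. Let $W=\mathbb C\times\mathbb C^T$, with coordinates $z_i$ and $(w_v)_{v\in T}$. The $w_e$ are nonzero linear forms on $W$. They have no common zero other than $0$, because $\Gamma$ is connected and meets both strands.

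Let $W^\circ\subset W$ be the set where all $w_e\neq0$. The Gauss map is invariant under simultaneous dilation of all coordinates. So $\Omega_\Gamma$ descends to the oriented manifold
$$M=(W^\circ\times D)/\mathbb R_{>0}.$$
Each ray from $0$ in the $z_i$-plane meets $\lambda$ once, and $\arg z_i$ is monotone along $\lambda$. Up to null sets, $\pi^{-1}(\lambda)\to M$ is therefore a diffeomorphism with constant orientation sign. Hence
$$\int_\lambda\eta_\Gamma=\pm\int_M\Omega_\Gamma,$$
and this integral converges absolutely by Lemma 1.

Fix an edge $e_0$. Put $E_0=E\setminus\{e_0\}$ and $X=\{p\in W^\circ:w_{e_0}(p)=1\}$. The map $(\phi,p,q)\mapsto(e^{i\phi}p,q)$ identifies $S^1\times X\times D$ with $M$. It turns $d\theta_E$ into $\pm d\phi\wedge d\theta_{E_0}$, and $\Xi$ does not involve $\phi$. Thus
$$\int_M\Omega_\Gamma=\pm2\pi\int_{X\times D}d\theta_{E_0}\wedge\Xi .$$

**Step 2: exchange angles and radii.** Insert cutoffs in $(r,q)\in\mathbb R^{E_0}\times D$ and integrate over $D$, as in Lemma 3. By dominated convergence, the last integral is a limit of finite sums of terms
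$$\int_XF(r)\,d\theta_{E_0}\wedge dr_I,\qquad F\in C_c^\infty(\mathbb R^{E_0}).$$
The integrands have top degree on the complex manifold $X$, so $J$ fixes them. By (5), it suffices to prove
$$\int_XF(r)\,dr_{E_0}\wedge d\theta_I=0. \tag{6}$$

**Step 3: move $F$ off the image of $r$.** The map $r:X\to\mathbb R^{E_0}$ is proper, because the $w_e$ embed $X$ as a closed subset of $(\mathbb C^*)^{E_0}$. By (1) and the assumption $k\ge2$,
$$\dim_{\mathbb C}X=|T|<|T|+k-1=|E_0|.$$
So the affine functions $w_e$ satisfy a relation $a_0+\sum_{e\in E_0}a_ew_e=0$ on $X$, with $a_f\neq0$ for some $f\in E_0$. By the triangle inequality, the image of $r$ misses the nonempty open set
$$O=\Big\{r:\ |a_f|\exp(r_f)>|a_0|+\sum_{e\ne f}|a_e|\exp(r_e)\Big\}.$$

Choose $\widetilde F\in C_c^\infty(O)$ with the same integral over $\mathbb R^{E_0}$ as $F$. Then $(F-\widetilde F)\,dr_{E_0}=d\beta$ for a compactly supported form $\beta$ on $\mathbb R^{E_0}$. Since $\widetilde F(r)=0$ on $X$, the left side of (6) equals
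$$\int_Xd\big(r^*\beta\wedge d\theta_I\big).$$
The form $r^*\beta$ has compact support, because $r$ is proper. The integral vanishes by Stokes' theorem. ∎

## 5. Rigidity

**Proposition 5.** Let $B=\sum c_\Gamma\eta_\Gamma$ be a finite real combination of graph forms of degrees $\ge2$. Suppose that $\int_{\partial\Delta}B=0$ for every solid triangle $\Delta\subset\mathrm{Conf}_n$. Then $B$ vanishes on every segment.

*Proof.* **Local primitives.** On a ball in $\mathrm{Conf}_n$ with centre $z^0$, put $f(z)=\int_{[z^0,z]}B$. The hypothesis gives
$$f(z')-f(z)=\int_{[z,z']}B \tag{7}$$
for all $z,z'$ in the ball. By Lemma 2, $f$ is continuous. Applying (7) along coordinate lines shows that $df=B$ as distributions.

Lemma 3 now gives $dJdf=0$, that is, $\partial\bar\partial f=0$. By Weyl's lemma, $f$ is smooth and pluriharmonic. The local forms $df$ glue to a smooth closed form. By (7), this form has the same integral as $B$ on every segment.

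**Periods.** The group $H_1(\mathrm{Conf}_n)$ is generated by meridians. Let $\lambda_\varepsilon$ be meridians for $(i,j)$ that shrink to a point $z^0\in\mathbb C^n$ whose only coincidence is $z^0_i=z^0_j$. The period $\int_{\lambda_\varepsilon}B$ does not depend on $\varepsilon$.

A diagram whose legs all lie on strands $i$ and $j$ contributes zero to this period, by Lemma 4. Every other diagram satisfies the hypothesis of Lemma 2 at $z^0$, so its contribution tends to zero as $\varepsilon\to0$. Hence all periods vanish, and there is a single-valued pluriharmonic function $f$ on $\mathrm{Conf}_n$ satisfying (7) on every segment.

**Boundedness.** The diagonals of $\mathbb C^n$ have real codimension two. Any two points of $\mathrm{Conf}_n$ can therefore be joined in $\mathrm{Conf}_n$ by two segments, through a generic intermediate point. Lemma 1 gives
$$|f(z)-f(z')|\le2\sum|c_\Gamma|.$$

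Fix all variables but one. Then $f$ is a bounded harmonic function on the complement of a finite set in $\mathbb C$. It extends harmonically to $\mathbb C$, and is constant by Liouville's theorem. So $df=0$, and (7) shows that $B$ has integral zero on every segment. ∎

## 6. Proofs of the theorems

### Proof of Theorem 2

Write the degree-one part of $A$ as $\frac1{2\pi}\sum_{i<j}a_{ij}\,d\theta_{ij}$, and put $a_{ji}=a_{ij}$. Necessarily $\varphi(t_{ij})=a_{ij}$, which gives uniqueness.

We check that the $a_{ij}$ satisfy the relations of $\mathfrak t_n$. A small loop of $z_i$ around $z_j$ commutes in $\pi_1(\mathrm{Conf}_n)$ with a small loop of $z_k$ around $z_l$. It also commutes with a loop of $z_k$ around the close pair $z_i,z_j$. The transports of these three loops are
$$1+a_{ij}+\cdots,\qquad 1+a_{kl}+\cdots,\qquad 1+a_{ik}+a_{jk}+\cdots.$$
Taking commutators in degree two gives $[a_{ij},a_{kl}]=0$ and $[a_{ij},a_{ik}+a_{jk}]=0$. So $\varphi$ exists.

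By (B) and (3), $A'=\varphi(\omega_n)$ is a flat graph connection. It agrees with $A$ in degree one. Suppose that the two agree in all degrees below $k$, where $k\geq2$.

The transports of $A$ and $A'$ around a solid triangle $\Delta$ both equal $1$. In degree $k$, their iterated integrals of length at least two coincide, since these involve only components of lower degree. Therefore
$$\int_{\partial\Delta}(A_k-A'_k)=0.$$
Apply any linear functional on $R_k$, and then Proposition 5. This gives $A_k=A'_k$, and the theorem follows by induction. ∎

### Proof of Theorem 1

By (A), $P_n$ is a flat graph connection. Its degree-one coefficients are $\iota(t_{ij})$. Theorem 2 gives $P_n=\iota(\omega_n)$ on every segment. Both connections are flat, so their transports agree along every path in $\mathrm{Conf}_n$.

The two associators are transports along the open segment $\{(0,s,1):0<s<1\}$. The bound in Lemma 1 is uniform over its closed subsegments, so all the iterated integrals converge absolutely. Passing to the limit gives $\Phi_{CS}=\iota(\Phi_{AT})$. The pentagon and hexagon equations follow from (B). ∎

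### Proof of Theorem 3

We use the following facts about Poirier's functor, in the form given by Lescop.

**(C)** [P2], [L1, §1]. *The invariant $Z^\ell$ is a functor on framed $q$-tangles with degree-zero part $1$. It is invariant under rotation by $180^\circ$ about the vertical axis. Adding a positive curl to a cap multiplies its value by $\exp(\alpha)$. The element $\alpha$ is a combination of diagrams with two legs. For a framed link $L$, the series $Z^\ell(L)$ is obtained from $Z^K(L)$ by replacing each chord with $2\alpha$.*

Let $c\in\mathcal A_1$ be the value of a cap. It is invertible. By rotation invariance, it does not depend on the direction in which the cap is traversed.

A cap with a curl is a crossing followed by a cap. By (A) and Theorem 1 for $n=2$, the crossing has value $\iota(\exp(\pm t_{12}/2))$. Joining the upper ends of the two strands turns $\iota(t_{12}^m)$ into $m$ nested chords. There is a sign $(-1)^m$, because one strand is traversed downwards. An isolated chord can be moved freely along a strand, so the result is $(-\Theta)^m$. Hence
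$$\exp(\alpha)\,c=\exp(\mp\Theta/2)\,c .$$
Thus $\alpha=\mp\Theta/2$. The known degree-one part fixes the sign, so $\alpha=\Theta/2$.

Replacing each chord with $2\alpha=\Theta$ is the identity map. By (C), $Z^\ell(L)=Z^K(L)$. ∎
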